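\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathpazo,mathrsfs,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\CC}{\mathscr C}
\newcommand{\WW}{\mathscr W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
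\newcommand{\cW}{\mathcal W}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ut}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline\otimes}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Emb}{Emb}

\begin{document}

\title[Realization of non-rigid tensor categories]
{Realization of non-rigid C$^*$-tensor categories as embeddings of property (T) factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The embeddings of a II$_1$ factor $M$ into its amplifications, of finite or infinite index, form a W$^*$-tensor category $\Emb(M)$. We determine which categories arise in this way from factors with property (T). They are exactly the complete, countably generated W$^*$-tensor categories with simple unit that carry a Markov trace, namely a multiplicative trace satisfying a commuting square condition. Neither conjugates nor semisimplicity are assumed, and every Markov trace is realized as the Murray--von Neumann dimension.

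The construction uses amalgamated free products and an action of a relatively hyperbolic Kazhdan group, defined by equations that can be solved one generator at a time.
\end{abstract}

\maketitle

\section{Introduction}

Every II$_1$ factor $M$ carries a tensor category of its own. Normal unital embeddings $M\to M^t$, $t>0$, can be composed, added and compared by means of intertwiners. Equivalently, one takes the $M$-$M$ bimodules of finite right dimension with Connes fusion. This invariant was considered by Ioana \cite{Io}, and we denote it by $\Emb(M)$. Its invertible objects record the outer automorphism group and the fundamental group of $M$. The objects admitting a conjugate are the embeddings of finite Jones index, and they form a rigid C$^*$-tensor category. The other objects have infinite index, and their intertwiner algebras may be diffuse.

In a rigid category, the conjugate equations produce a dimension and a trace \cite{LR}. Without conjugates a trace is an additional datum, and $\Emb(M)$ comes with one. It is multiplicative, and the algebras $\End(XY)$ and $\End(YZ)$ form a commuting square over $\End(Y)$ inside $\End(XYZ)$. We call such a trace a \emph{Markov trace}. The second condition is modelled on what remains of Popa's axioms for standard $\lambda$-lattices \cite{Po1} when the Jones projections are removed.

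The problem of realizing an abstract category on a factor has mostly been studied in the rigid case. Yamagami \cite{Ya} used amalgamated free products, Brothier, Hartglass and Penneys \cite{BHP} used free group factors, and Giorgetti and Yuan \cite{GY} obtained endomorphisms of factors of type II or III, with no restriction on the spectrum. These results give a full subcategory. Determining the whole category requires Popa's deformation/rigidity theory. This was done for finite index bimodules in \cite{Va,FR}, building on \cite{IPP}. For arbitrary embeddings, Deprez \cite{De} realized all countable left cancellative semigroups, and Popa and Vaes \cite{PV2} computed many further examples. None of these factors has property (T). Within that class, Chifan, Ioana, Osin and Sun realized all countable groups as outer automorphism groups \cite{CIOS1} and described the embeddings between certain group factors \cite{CIOS3}. Chifan, Drimbe and Ioana proved that every separable II$_1$ factor embeds in one with property (T) \cite{CDI1}. Very recently, Suzuki \cite{Su} found the first property (T) factors with non-trivial fundamental group, and \cite{CDI2} gave property (T) group factors that embed in all their amplifications.

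The aim of this paper is to remove rigidity from the realization problem and to solve it for the whole category. We prove (Theorem~\ref{main}):
\begin{quote}
\emph{A W$^*$-tensor category with simple unit is equivalent to $\Emb(M)$, for some II$_1$ factor $M$ with property (T), if and only if it is complete, countably generated and carries a Markov trace.}
\end{quote}
So the two identities defining a Markov trace are the only algebraic constraints on the embeddings of a II$_1$ factor, even one with property (T). The factors we obtain are far from amenable. We do not settle the question raised in \cite{BHP,GY} of which rigid categories can be realized on the hyperfinite factor.

We borrow from \cite[Section 5]{GY} the device of a large algebra indexed by words of objects, on which the category acts by non-unital endomorphisms. The Fock space used there needs conjugates, and we replace it by a free product that needs only the Markov trace. The main new step produces property (T) without disturbing the action of the category. We let a Kazhdan group permute a family of unitaries $v_x$, and we impose relations $v_{x'}=v_xw$, where $w$ runs through a dense set of unitaries depending on the $v_x$ themselves. This imitates the small cancellation constructions of Rips and Olshanskii, but $w$ is not a group word, so that theory does not apply. Instead, we place the variables of $w$ halfway between $x$ and $x'$ in a hyperbolic graph. The relations can then be solved in order of distance from any base point, and the resulting trace does not depend on the base point.

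The paper is organized as follows. In Section~\ref{prelim} we collect the facts on bimodules that we need, define Markov traces, and show that $\Emb(M)$ has one.

In Section~\ref{algebras} we associate semifinite von Neumann algebras with a Markov trace, and we explain how they yield tensor functors.

In Section~\ref{construction} we construct the factor $M$ and prove that it has property (T).

In Section~\ref{realization} we classify the embeddings of $M$ and prove the main theorem. The argument uses an amalgam over a hyperfinite subfactor in general position, an idea due to Vaes \cite{Va}. We then discuss rigid categories, monoids, and categories with diffuse intertwiner algebras.

In Appendix~\ref{groups} we construct the groups that we use. In Appendix~\ref{technical} we prove two technical results on bimodules.

\section{Preliminaries}\label{prelim}

\subsection{Finite and weakly mixing bimodules}
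Von Neumann algebras have separable predual. If $(\cN,\Tr)$ is semifinite, we put $\widetilde\cN=B(\ell^2)\ovt\cN$. Algebras acting on the right always carry a fixed trace, and inclusions between them preserve it. A right $\cN$-module has the form $q(\ell^2\ot L^2\cN)$ for a projection $q\in\widetilde\cN$, and its dimension is $\Tr(q)$. We call $q\widetilde\cN q$ a \textbf{finite amplification} of $\cN$ if $\Tr(q)<\infty$.

Let $N$ be a finite von Neumann algebra. An $N$-$\cN$ bimodule is \textbf{finite} if its right dimension is finite. It is \textbf{weakly mixing} if it has no non-zero finite sub-bimodule. We use two standard facts from Popa's intertwining theory \cite[Section 2]{Po2}.

\begin{enumerate}
\item[(F1)] $L$ is weakly mixing if and only if $L\ot_\cN\overline L$ has no non-zero $N$-central vector. In that case, $L\ot_\cN\cK$ has no such vector for any $\cN$-$N$ bimodule $\cK$. Hence $L\ot_\cN\cK$ is weakly mixing for any $\cN$-$\cN'$ bimodule $\cK$. (If $T$ is a central vector, seen as a Hilbert--Schmidt operator into $L$, the spectral projections of $TT^*$ give finite sub-bimodules.)
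\item[(F2)] Let $\cN_0\subset\cN$, and let $L=q(\ell^2\ot L^2\cN_0)$ be a finite $N$-$\cN_0$ sub-bimodule of an $N$-$\cN$ bimodule $\cH$. The inclusion extends to a square integrable bimodular operator $\xi$ from $L\ot_{\cN_0}L^2\cN$ to $\cH$, with $E_{\widetilde\cN_0}(\xi^*\xi)=q$. By polar decomposition, $\overline{L\cN}$ is isomorphic to a sub-bimodule of $L\ot_{\cN_0}L^2\cN$. In particular it is finite.
\end{enumerate}

A II$_1$ factor $N$ has property (T) \cite{CJ} if there are a finite set in $N$ and an $\varepsilon>0$ such that every $N$-$N$ bimodule with a unit vector $\varepsilon$-commuting with this set has a non-zero central vector. For such $N$ we have the following.

\begin{enumerate}
\item[(T1)] If $\cN$ is generated by an increasing sequence of subalgebras $\cN_k$, every non-zero finite $N$-$\cN$ bimodule $L$ contains a non-zero finite $N$-$\cN_k$ sub-bimodule for some $k$. (The compressed Jones projections are almost central vectors in $L\ot_{\cN_k}\overline L$.)
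\item[(T2)] If $\cN=\cN_1*_{\cN_0}\cN_2$ has finite trace, every non-zero finite $N$-$\cN$ bimodule contains a non-zero finite $N$-$\cN_i$ sub-bimodule for $i=1$ or $i=2$. This is the theorem of Ioana, Peterson and Popa \cite[Theorem 4.3]{IPP}, applied to a corner of $M_n(\cN)$; see also \cite{Ho}.
\item[(T3)] There is a countable family of finite $N$-$\cN$ bimodules such that every finite $N$-$\cN$ bimodule is contained in a multiple of their direct sum.
\end{enumerate}

To see (T3), take homomorphisms $\theta\colon N\to q\widetilde\cN q$ and $\theta'\colon N\to q'\widetilde\cN q'$. Suppose they are close enough in $L^2\widetilde\cN$ on $1$ and on the finite set above. Then $qq'$ is almost central in $q(L^2\widetilde\cN)q'$, so $\theta$ and $\theta'$ are not disjoint. Since $L^2\widetilde\cN$ is separable, a maximal family of pairwise disjoint non-zero finite bimodules is countable.

\subsection{Markov traces}
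A \textbf{W$^*$-tensor category} is a C$^*$-tensor category whose arrow spaces have preduals and whose tensor product is normal in each variable. We assume that it is strict, has finite direct sums and subobjects, and has a simple unit $\ut$. We write $XY$ for $X\ot Y$.

\begin{definition}\label{markov}
A \textbf{Markov trace} on $\CC$ is a family of faithful normal finite traces $\Tr$ on the algebras $\End(X)$, with $\Tr(I_\ut)=1$ and $\Tr(st)=\Tr(ts)$ for $t\in\Hom(X,Y)$, $s\in\Hom(Y,X)$, that satisfies the following. Put $d_X=\Tr(I_X)$.
\begin{enumerate}
\item[(M1)] $\Tr(s\ot t)=\Tr(s)\Tr(t)$ for $s\in\End(X)$ and $t\in\End(Y)$.
\item[(M2)] For $X\neq0$, define $\phi_X\colon\Hom(XY,XY')\to\Hom(Y,Y')$ by
\[
\Tr(\phi_X(a)b)=d_X^{-1}\Tr\big(a(I_X\ot b)\big),\qquad b\in\Hom(Y',Y).
\]
Then $\phi_X(a\ot I_Z)=\phi_X(a)\ot I_Z$ for all $a$ and $Z$.
\end{enumerate}
\end{definition}

By (M1), $I_X\ot\phi_X$ is the trace preserving conditional expectation onto the arrows of the form $I_X\ot b$. So (M2) is the commuting square condition of the Introduction. The maps $\phi_X$ are left inverses in the sense of \cite{LR}.

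We say that $\CC$ is \textbf{countably generated} if each $\End(X)$ has separable predual, and there is a countable set of objects such that every non-zero object receives a non-zero arrow from one of them. We say that $\CC$ is \textbf{complete} if it contains $\bigoplus_nX_n$ whenever $\sum_nd_{X_n}<\infty$.

For a II$_1$ factor $M$, the category $\Emb(M)$ consists of the finite $M$-$M$ bimodules. We give it the trace that defines the right dimension.

\begin{proposition}\label{necessity}
$\Emb(M)$ is complete, and its trace is a Markov trace. If $M$ has property (T), then $\Emb(M)$ is countably generated.
\end{proposition}

\begin{proof}
Completeness is clear, and the last statement is (T3). Write $X=p(\C^n\ot L^2M)$, so that $XY=p(\C^n\ot Y)$. An arrow $s\in\End(X)$ is a matrix over $M$. If $t\in\End(Y)$, then $x\mapsto\Tr(xt)$ is a trace on $M$. Therefore $\Tr(s\ot t)=\sum_i\Tr(s_{ii}t)=\sum_i\tau(s_{ii})\Tr(t)$, which is (M1).

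An arrow $a\in\Hom(XY,XY')$ is a matrix of right module maps $Y\to Y'$, and $\phi_X(a)=d_X^{-1}\Pi(\sum_ia_{ii})$. Here $\Pi(b)$ is the orthogonal projection of $b$ onto $\Hom(Y,Y')$, that is, the element of least $2$-norm in the closed convex hull of $\{ubu^*:u\in\cU(M)\}$. The map $b\mapsto b\ot I_Z$ commutes with conjugation by $\cU(M)$ and scales the $2$-norm by a constant. So it commutes with $\Pi$, which gives (M2).
\end{proof}

\section{From Markov traces to operator algebras}\label{algebras}

From now on, $\CC$ is countably generated and has a Markov trace. Fix a countable generating set of non-zero objects, and let $\WW$ be the free monoid of words in it. The arrows between two words are the arrows between the corresponding tensor products. Different words are kept distinct, as in \cite{GY}, and the empty word is denoted by $\ut$.

Let $\cB$ be the von Neumann algebra of bounded matrices $(t_{Y,X})_{X,Y\in\WW}$ with $t_{Y,X}\in\Hom(X,Y)$. It has a semifinite trace $\Tr$ and diagonal projections $p_X$, and $p_\ut\cB p_\ut=\C p_\ut$. For $Z\in\WW$, tensoring each entry on the right by $I_Z$ gives a non-unital normal endomorphism $\rho_Z$ of $\cB$. It satisfies $\rho_Z(p_X)=p_{XZ}$ and $\Tr\circ\rho_Z=d_Z\Tr$. For $f\in\Hom(Z,Z')$ we put $\hat f=\sum_XI_X\ot f\in\cB$.

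\begin{definition}
A \textbf{$\CC$-algebra} is a semifinite von Neumann algebra $\cA\supset\cB$, with trace preserving expectation $E\colon\cA\to\cB$, together with normal $*$-endomorphisms $\rho_Z$ extending those of $\cB$, such that
\[
\rho_\ut=\mathrm{id},\qquad \rho_{Z'}\rho_Z=\rho_{ZZ'},\qquad E\rho_Z=\rho_ZE,\qquad \hat f\rho_Z(a)=\rho_{Z'}(a)\hat f
\]
for all $a\in\cA$ and $f\in\Hom(Z,Z')$.
\end{definition}

\begin{lemma}\label{examples}
The following are $\CC$-algebras.
\begin{enumerate}
\item $\cB\ovt N$, for a tracial von Neumann algebra $N$.
\item For a non-zero object $U$, the algebra $\cB^U$ of bounded matrices with entries in $\Hom(UX,UY)$. It contains $\cB$ through $t\mapsto I_U\ot t$.
\item The amalgamated free product over $\cB$ of countably many $\CC$-algebras.
\item The crossed product of a $\CC$-algebra by a trace preserving action of a countable group that fixes $\cB$ pointwise and commutes with all $\rho_Z$.
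\end{enumerate}
\end{lemma}

\begin{proof}
In (1), use $\rho_Z\ot\mathrm{id}$. In (2), use the trace $d_U^{-1}\Tr$ and tensor on the right by $I_Z$. The expectation is $\phi_U$ applied entrywise, so $E\rho_Z=\rho_ZE$ is exactly (M2).

In (3), $\rho_Z$ maps reduced words to reduced words. So on the algebraic free product it commutes with $E$ and scales the trace by $d_Z$. It is therefore well defined and extends normally. In (4), put $\rho_Z(au_g)=\rho_Z(a)u_g$, which again scales the trace. The remaining identities can be checked on generators.
\end{proof}

Let $\cD$ be the free product over $\cB$ of the $\CC$-algebras $\cB^{\ut\oplus X}$, $X\in\WW$.

\begin{lemma}\label{connected}
$\cD'\cap\cB=\C1$.
\end{lemma}

\begin{proof}
An element $z\in\cD'\cap\cB$ is diagonal, with entries $z_X\in\End(X)$. Let $j_0\colon\ut\to U$ and $j_1\colon X\to U$ be the isometries of $U=\ut\oplus X$. Then $s=(j_0\ot I_X)j_1^*\in\Hom(U,UX)$ belongs to $p_X\cB^Up_\ut$. The equation $zs=sz$ reads $(j_0\ot I_X)z_Xj_1^*=z_\ut s$. Hence $z_X=z_\ut I_X$.
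\end{proof}

For a $\CC$-algebra $\cA$, let
\[
\cA^\flat=\{y\in\cB'\cap\cA:\rho_Z(y)=\rho_Z(1)y\ \text{for all }Z\in\WW\},
\]
and call its elements \textbf{flat}. The map $y\mapsto p_\ut y$ is an isomorphism of $\cA^\flat$ onto $p_\ut\cA p_\ut$, with inverse $x\mapsto x^\flat=\sum_Z\rho_Z(x)$. Indeed, $x^\flat$ commutes with $\cB$ by the last identity in the definition of a $\CC$-algebra. The algebra $1\ot N$ in Lemma~\ref{examples}(1) and the unitaries $u_g$ in Lemma~\ref{examples}(4) are flat.

\begin{proposition}\label{functor}
Let $\cM$ be a $\CC$-algebra which is a factor. Suppose that $M=\cM^\flat$ is of type II$_1$ and that $M'\cap\cM=\cB$. Then $F(X)=p_X(L^2\cM)p_\ut$, $X\in\WW$, extends to a trace preserving, fully faithful unitary tensor functor $F\colon\CC\to\Emb(M)$.
\end{proposition}

\begin{proof}
The factor $M$ acts on $F(X)$ by left and right multiplication, and arrows act by left multiplication. The right module maps $F(X)\to F(Y)$ are the elements of $p_Y\cM p_X$. The bimodule maps are those lying in $M'\cap\cM=\cB$. So $F$ is fully faithful on words and preserves the trace.

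Define $F(X)\ot_MF(Y)\to F(XY)$ by $\xi\ot\eta\mapsto\rho_Y(\xi)\eta$, for $\xi\in p_X\cM p_\ut$. This map is bimodular and preserves inner products. It is onto because $\cM$ is a factor, so that $p_X=\sum_i\xi_i\xi_i^*$ with $\xi_i\in p_X\cM p_\ut$. It is associative because $\rho_Z\rho_Y=\rho_{YZ}$. It is natural because $\rho_Y(f)=f\ot I_Y$ and $\hat g\rho_Y(\xi)=\rho_{Y'}(\xi)\hat g$.

Every object of $\CC$ is a countable direct sum of subobjects of words. By normality, $F$ and its tensor structure extend to such sums.
\end{proof}

Let $\cA_0\subset\cA$ be $\CC$-algebras. A family of flat unitaries in $\cA$ is \textbf{free over $\cA_0$} if each of them generates with $\cB$ a copy of $\cB\ovt L\Z$, as the canonical generator of $L\Z$, and these copies and $\cA_0$ are free over $\cB$.

\begin{lemma}\label{nielsen}
Let $(v_x)_{x\in T}$ be free over $\cA_0$, and let $\ell\colon T\to\N$ be a function. For each $x$, let $w_x$ be a flat unitary in the algebra generated by $\cA_0$ and the $v_y$ with $\ell(y)<\ell(x)$. Then $(v_xw_x)_{x\in T}$ is free over $\cA_0$ and generates with $\cA_0$ the same algebra as $(v_x)_{x\in T}$.
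\end{lemma}

\begin{proof}
We argue by induction on the level $\ell$. Within a level, finitely many unitaries can be changed one at a time. So it is enough to treat a single $v$ and a flat unitary $w\in\cA_0$. Freeness of $v$ means that
\[
E(c_0v^{\epsilon_1}c_1\cdots v^{\epsilon_n}c_n)=0
\]
whenever $n\geq1$, $\epsilon_i=\pm1$, $c_i\in\cA_0$, and $E(c_i)=0$ at each place where $\epsilon_i\neq\epsilon_{i+1}$. If $v$ is replaced by $vw$, the coefficient at such a place is either unchanged or becomes $wc_iw^*$. Since $w$ commutes with $\cB$ and $E$ preserves the trace, $E(wc_iw^*)=E(c_i)=0$.
\end{proof}

\section{A property (T) factor via elimination of generators}\label{construction}

\begin{notation}\label{choices}
We make the following choices, in this order.
\begin{enumerate}
\item $\cF$ is the free product over $\cB$ of countably many copies of $\cD$ and countably many copies of $\cB\ovt L\Z$.
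\item $\Sigma$ is an ICC property (T) group with no non-trivial homomorphism into the unitary group of a finite amplification of $\cF\ovt R_0$, where $R_0$ is the hyperfinite II$_1$ factor (Lemma~\ref{group}). We put $Q_1=Q_2=L\Sigma$, $Q=Q_1\ovt Q_2$ and $\cQ=\cB\ovt Q$.
\item $R\subset Q$ is a hyperfinite II$_1$ subfactor with the following properties, where $\cR=\cB\ovt R$. The $R$-$R$ bimodule $L^2Q\ominus L^2R$ is weakly mixing. Every finite $Q$-$\cQ$ bimodule without non-zero $Q$-central vectors is weakly mixing as an $R$-$\cR$ bimodule.
\item $H$ is a torsion-free property (T) group, hyperbolic relative to an infinite solvable subgroup $S\neq H$, with no non-trivial homomorphism into the unitary group of a finite amplification of $\cQ$ (Lemma~\ref{group}). It is bi-exact, and $S$ is malnormal.
\item $H$ acts on $R\cong R_0^{\ot H}$ by the Bernoulli shift. We write $Q*_R(R\rtimes H)=A\rtimes H$, where $A$ is the free product over $R$ of the algebras $u_gQu_g^*$, $g\in H$.
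\item $\cP_0$ is the free product over $\cB$ of $\cB\ovt A$ and of copies $\cD_g$ of $\cD$, $g\in H$. The group $H$ acts on $\cP_0$ by its action on $A$ and by permuting the $\cD_g$. We denote this action by $\sigma$.
\end{enumerate}
To obtain (3), take the countable family of finite $Q$-$\cQ$ bimodules given by (T3). Remove from each member the sub-bimodule generated by its $Q$-central vectors, and apply Lemma~\ref{coarse} to the direct sum of what remains. The hypothesis of that lemma holds by (2).
\end{notation}

The set $V=H/S$ is the vertex set of a connected hyperbolic graph on which $H$ acts (Appendix~\ref{groups}). Let $d$ be its metric and $o=S\in V$.

We introduce a variable $v_x$ for each $x\in V$, to be evaluated at a flat unitary of a $\CC$-algebra containing $\cP_0$. Fix a countable weakly dense $*$-subalgebra of $\cP_0$ over $\mathbb Q[i]$. Consider the expressions
\[
w=\exp\big(i(p_\ut hp_\ut)^\flat\big),
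\]
where $h$ is a self-adjoint non-commutative polynomial in the $v_x^{\pm1}$ with coefficients in this subalgebra. Enumerate them as $w_3,w_4,\dots$, and put
\[
w_1=\lambda,\qquad w_2=v_o,
\]
where $\lambda$ is a scalar of modulus one which is not a root of unity. Let $F_i\subset V$ be the finite set of indices of the variables occurring in $w_i$. The value of $w_i$ is a flat unitary. It lies in the algebra generated by $\cP_0$ and the $v_x$, $x\in F_i$, because that algebra is invariant under all $\rho_Z$. For $g\in H$, let $w_i^g$ be obtained from $w_i$ by applying $\sigma_g$ to the coefficients and replacing each $v_x$ by $v_{gx}$.

By Lemma~\ref{schottky}, there are $a_i,b_i\in H$ with the following two properties.
\begin{enumerate}
\item[(S1)] Put $D(y)=\{z\in V:d(z,y)\leq d(z,o)+2\}$. The sets $D(sa_i^\epsilon o)$, for $(s,i,\epsilon)\in S\times\N\times\{\pm1\}$, are pairwise disjoint.
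\item[(S2)] $d(z,b_ix)\leq\max\{d(z,o),d(z,a_io)\}-3$ for all $z\in V$ and $x\in F_i$.
\end{enumerate}
In particular $a_i\notin S$, since $D(o)=V$. We will solve the system
\begin{equation}\label{system}
v_{ga_io}=v_{go}\,w_i^{gb_i},\qquad g\in H,\ i\geq1.
\end{equation}

Call the pair $(g,i)$ a \emph{link}, with \emph{ends} $go$ and $ga_io$ and \emph{support} $gb_iF_i$. Fix a base point $z\in V$, and call $\ell_z(x)=d(z,x)$ the \emph{height} of $x$. The \emph{top} of the link $(g,i)$ is $ga_io$ if $\ell_z(ga_io)\geq\ell_z(go)$, and $go$ otherwise. Let $T_z\subset V$ be the set of \emph{roots}, that is, of vertices which are not the top of any link. Then $z\in T_z$ and $gT_z=T_{gz}$.

A link with ends $x$ and $y$ is \emph{low at $x$} if $\ell_z(y)\leq\ell_z(x)+2$. A link is always low at its top. The links at $o$ lead to the vertices $sa_i^{\pm1}o$. After a translation, (S1) and (S2) therefore say:
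\begin{itemize}
\item at most one link is low at any given vertex;
\item the heights on the support of a link are at least $3$ less than the height of its top.
\end{itemize}

\begin{lemma}\label{solve}
Every family $(v_x)_{x\in T_z}$ of flat unitaries in a $\CC$-algebra containing $\cP_0$ extends uniquely to a solution of \eqref{system}. Each $v_x$ lies in the algebra generated by $\cP_0$ and the $v_y$ with $y\in T_z$ and $\ell_z(y)\leq\ell_z(x)$.
\end{lemma}

\begin{proof}
A vertex $x\notin T_z$ is the top of exactly one link. Let $y$ be its other end. If $\ell_z(y)=\ell_z(x)$, this link is also low at $y$, so $y$ is a root. Otherwise $\ell_z(y)<\ell_z(x)$. The equation of the link has the form $v_x=v_yw^{\pm1}$, where $w$ involves only variables of height less than $\ell_z(x)$. This defines $v_x$ by induction on the height. Every link has a top, so all the equations hold.
\end{proof}

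Let $\cP$ be the free product over $\cB$ of $\cP_0$ and of copies of $\cB\ovt L\Z$ indexed by $T_o$. Let $(v_x)_{x\in V}$ be the solution of \eqref{system} whose values on $T_o$ are the canonical generators.

\begin{proposition}\label{basepoint}
For every $z\in V$, the family $(v_x)_{x\in T_z}$ is free over $\cP_0$ and generates $\cP$ together with $\cP_0$.
\end{proposition}

\begin{proof}
The graph is connected, so it is enough to pass from $z$ to an adjacent vertex $z'$. We have $|\ell_z-\ell_{z'}|\leq1$. Call a link \emph{flipped} if its top is one end $y$ for $z$, and the other end $x$ for $z'$. For such a link,
\[
0\leq\ell_z(y)-\ell_z(x)\leq2,\qquad 0\leq\ell_{z'}(x)-\ell_{z'}(y)\leq2.
\]
So it is low at both ends, for both base points. Consequently no other link has top $x$ or $y$, for either base point, and distinct flipped links have no common end. It follows that $x\in T_z$ and $y\in T_{z'}$, and that $T_{z'}$ is obtained from $T_z$ by replacing $x$ with $y$ for each flipped link.

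The equation of this link reads $v_y=v_xw^{\pm1}$. On its support we have $\ell_z\leq\ell_z(y)-3<\ell_z(x)$. By Lemma~\ref{solve}, $w$ lies in the algebra generated by $\cP_0$ and the roots in $T_z$ of height less than $\ell_z(x)$. Now apply Lemma~\ref{nielsen}.
\end{proof}

Let $g\in H$. Since $gT_o=T_{go}$, Proposition~\ref{basepoint} shows that $\sigma_g$ extends to a trace preserving automorphism of $\cP$ with $\sigma_g(v_x)=v_{gx}$ for $x\in T_o$. It commutes with all $\rho_Z$, as one checks on generators. The system \eqref{system} is invariant under translation, so induction on the height gives $\sigma_g(v_x)=v_{gx}$ for all $x\in V$. Thus $\sigma$ is an action of $H$ on $\cP$. We put
\[
\cM=\cP\rtimes H,\qquad P=\cP^\flat,\qquad M=\cM^\flat=P\rtimes H,\qquad v=v_o.
\]
Note that $M$ contains $Q$, $v$ and all $u_g$, and that $v$ commutes with $u_s$ for $s\in S$.

\begin{lemma}\label{structure}
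\leavevmode
\begin{enumerate}
\item For some $\cR$-$\cR$ bimodule $\cW$, there is an isomorphism of $\cQ$-$\cQ$ bimodules
$L^2\cM\ominus L^2\cQ\cong L^2\cQ\ot_\cR\cW\ot_\cR L^2\cQ$.
\item $R'\cap\cM=\cB$, and $\cM$ is a factor.
\item If $x\in L^2\cM$ commutes with all $u_s$, $s\in S$, and $u_{a_1}xu_{a_1}^*=\lambda x$, then $x\in(L^2\cB)v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
L^2\cM=\big(L^2\cB\ot L^2(A\rtimes H)\big)\oplus\bigoplus_{g\in H}\big(L^2\cP\ominus L^2(\cB\ovt A)\big)u_g .
\]
Since $\cB\ovt A$ is a free factor of $\cP$ over $\cB$, the second summand has the form $L^2A\ot\cW_0\ot L^2A$, where $A$ acts on the outer legs and $\cB$ on the middle one. As a $\cQ$-$\cQ$ bimodule it is therefore of the kind required in (1), and it has no non-zero $R$-central vectors. For the first summand, (1) follows from the decomposition of $Q*_R(R\rtimes H)$ into reduced words.

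The same decomposition shows that $L^2(A\rtimes H)\ominus L^2(R\rtimes H)$ is a direct sum of $R$-$R$ bimodules of the form $u_g(L^2Q\ominus L^2R)\ot_R\cK$. These are weakly mixing, by Notation~\ref{choices}(3) and (F1). The Bernoulli action is outer, so $R'\cap\cM=\cB$. By Lemma~\ref{connected}, $\cM$ is a factor. This proves (2).

For (3), write $x=\sum_gx_gu_g$. The function $g\mapsto\|x_g\|_2$ is square summable and invariant under conjugation by $S$ and by $a_1$. If $x_g\neq0$, then $g$ centralizes finite index subgroups of $S$ and of $a_1Sa_1^{-1}$. By malnormality, $g\in S\cap a_1Sa_1^{-1}=\{e\}$. So $x$ is an $S$-invariant vector of $L^2\cP$.

The group $S$ preserves the free product decomposition of $\cP$ based at $o$. It permutes freely the algebras $\cD_g$ and, by malnormality, the roots other than $o$. Its action on $A$ is mixing. Hence, if a reduced word has a letter in any free factor other than $\cB\ovt\{v\}''$, its translates by $s$ tend weakly to $0$ as $s\to\infty$ in $S$. Therefore $x=\sum_kc_kv^k$ with $c_k\in L^2\cB$. Since $\sigma_{a_1}(v)=\lambda v$, only $c_1$ can be non-zero.
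\end{proof}

\begin{theorem}\label{propT}
$M$ is a II$_1$ factor with property (T). It is generated by $v$ and the unitaries $u_g$, $g\in H$.
\end{theorem}

\begin{proof}
By Lemma~\ref{structure}(2), $M$ is a factor. It is finite and contains $R$. By \eqref{system},
\begin{equation}\label{six}
w_i=u_{b_i}^*\,v^*\,u_{a_i}\,v\,u_{a_i}^*\,u_{b_i}.
\end{equation}
By Kaplansky's density theorem, the values of the $w_i$ are strongly dense in $\cU(P)$. This proves the second statement.

Let $\xi$ be a unit vector in an $M$-$M$ bimodule which almost commutes with $v$ and with the $u_g$ for $g$ in a Kazhdan set of $H$. Given $\varepsilon>0$, if the tolerance is small enough then $\|u_g\xi-\xi u_g\|\leq\varepsilon$ for all $g\in H$, and $\|v\xi-\xi v\|\leq\varepsilon$. By \eqref{six} and density, $\|w\xi-\xi w\|\leq6\varepsilon$ for all $w\in\cU(P)$. So conjugation by the group $\{wu_g:w\in\cU(P),\,g\in H\}$ moves $\xi$ by at most $7\varepsilon$. If $\varepsilon<1/7$, the vector of least norm in the closed convex hull of this orbit is non-zero. It is $M$-central.
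\end{proof}

\section{Realization as embeddings of $M$}\label{realization}

By Lemma~\ref{structure}(2), Proposition~\ref{functor} applies and gives a fully faithful functor $F\colon\CC\to\Emb(M)$. We now show that it accounts for all embeddings. Fix a finite $M$-$M$ bimodule $K$ and put
\[
\cH=K\ot_Mp_\ut L^2\cM.
\]
This is a finite $M$-$\cM$ bimodule, and $K=\cH p_\ut$.

\begin{lemma}\label{malnormal}
Let $N$ be a finite von Neumann algebra, and let $\cH'$ be a finite $N$-$\cM$ bimodule which is weakly mixing as an $N$-$\cR$ bimodule. Then the closed span of all finite $N$-$\cQ$ sub-bimodules of $\cH'$ is finite over $\cQ$.
\end{lemma}

\begin{proof}
Let $L=q(\ell^2\ot L^2\cQ)\subset\cH'$ be a finite $N$-$\cQ$ sub-bimodule. By Lemma~\ref{structure}(1),
\[
L^2(q\widetilde\cM q)\ominus L^2(q\widetilde\cQ q)\cong L\ot_\cR\cW\ot_\cR\overline L.
\]
By (F1), this has no non-zero $N$-central vectors. So the relative commutant of $N$ in $q\widetilde\cM q$ lies in $q\widetilde\cQ q$. The operator $\xi$ of (F2) then satisfies $\xi^*\xi=E_{\widetilde\cQ}(\xi^*\xi)=q$. Hence $\dim_\cQ L\leq\dim_\cM\cH'$. The finite sub-bimodules form a directed family, so the same bound holds for their closed span.
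\end{proof}

\begin{lemma}\label{locate}
As a right $\cM$-module, $\cH$ is generated by its finite $Q$-$\cQ$ sub-bimodules.
\end{lemma}

\begin{proof}
It is enough to show that every non-zero $Q$-$\cM$ sub-bimodule $\cH'\subset\cH$ contains a non-zero finite $Q$-$\cQ$ sub-bimodule. Apply Lemma~\ref{solid} to $\cH'p_\ut$. After exchanging $Q_1$ and $Q_2$ if necessary, it gives a non-zero finite $Q_1$-$P$ sub-bimodule. By (F2), $\cH'$ then contains a non-zero finite $Q_1$-$\cP$ sub-bimodule.

Write $\cP=(\cB\ovt A)*_\cB\cF_0$, where $\cF_0$ is generated by the $\cD_g$ and the $v_x$, $x\in T_o$. It is isomorphic to a subalgebra of $\cF$. For a finite sum $p$ of projections $p_X$, let $\cP_p$ be generated by $\cF_0$ and $p\cB p\ovt A$. These algebras increase to $\cP$, and
\[
p\cP_pp=(p\cB p\ovt A)*_{p\cB p}\,p\cF_0p.
\]
By (T1), for large $p$ the space $\cH'p$ contains a non-zero finite $Q_1$-$p\cP_pp$ sub-bimodule. By Notation~\ref{choices}(2), there is no non-zero finite $Q_1$-$p\cF_0p$ bimodule. So (T2) gives a non-zero sub-bimodule which is finite over $p\cB p\ovt A$.

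Next, $A$ is an increasing union of free products over $R$ of finitely many algebras $u_gQu_g^*$. Applying (T1) once and (T2) repeatedly, we obtain a non-zero sub-bimodule which is finite over $p\cB p\ovt u_gQu_g^*$ for some $g$. Multiplying it on the right by $u_g$, and then by $\cQ$, gives a non-zero finite $Q_1$-$\cQ$ sub-bimodule of $\cH'$.

Let $\cK$ be the closed span of all such sub-bimodules. By Notation~\ref{choices}(2), every $Q_1$-$\cR$ bimodule is weakly mixing. So $\cK$ is finite over $\cQ$, by Lemma~\ref{malnormal}. It is invariant under $Q_2$, because $Q_2$ commutes with $Q_1$. Thus $\cK$ is a non-zero finite $Q$-$\cQ$ bimodule.
\end{proof}

\begin{lemma}\label{central}
As a right $\cM$-module, $\cH$ is generated by its $Q$-central vectors.
\end{lemma}

\begin{proof}
Let $\cH_0$ be the right $\cM$-submodule generated by the finite $R$-$\cR$ sub-bimodules of $\cH$, and let $\cH_1$ be its orthogonal complement. The unitaries $u_g$ normalize $R$, so both spaces are invariant under left multiplication by $R$ and by the $u_g$.

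Let $\cK$ be the closed span of the finite $R$-$\cQ$ sub-bimodules of $\cH_1$. It is invariant under the $u_g$, and it is finite over $\cQ$ by Lemma~\ref{malnormal}. So $g\mapsto u_g|_\cK$ is a homomorphism from $H$ into the unitary group of a finite amplification of $\cQ$. By Notation~\ref{choices}(4), it is trivial. But for $g\neq e$ the element $u_g$ is a Haar unitary of $M$, and so it has no non-zero fixed vector in $\cH$. Hence $\cK=0$.

Now let $L\subset\cH$ be a finite $Q$-$\cQ$ sub-bimodule without non-zero $Q$-central vectors. By Notation~\ref{choices}(3), $L$ is a weakly mixing $R$-$\cR$ bimodule. By (F2) and Lemma~\ref{structure}(1),
\[
\overline{L\cM}\subset L\ot_\cQ L^2\cM\cong L\oplus\big(L\ot_\cR\cW\ot_\cR L^2\cQ\big).
\]
So $\overline{L\cM}$ is a weakly mixing $R$-$\cR$ bimodule, by (F1). The projection onto it commutes with $R$ and with the right action of $\cM$. This projection therefore vanishes on $\cH_0$. Thus $L\subset\cH_1$, and then $L\subset\cK=0$.

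It follows that every finite $Q$-$\cQ$ sub-bimodule of $\cH$ is generated by $Q$-central vectors. Now apply Lemma~\ref{locate}.
\end{proof}

\begin{proposition}\label{surjective}
$K\cong\bigoplus_nF(Y_n)$ for some objects $Y_n$ of $\CC$ with $\sum_nd_{Y_n}<\infty$.
\end{proposition}

\begin{proof}
Let $\cV\subset\cH$ be the space of $R$-central vectors. It is a right $\cB$-module. The $\cM$-valued inner product of two of its vectors commutes with $R$, so it lies in $L^1\cB$ by Lemma~\ref{structure}(2). By Lemma~\ref{central}, $\cH\cong\cV\ot_\cB L^2\cM$. In particular, $\cV$ has finite dimension over $\cB$.

The formula $\xi\mapsto u_g\xi u_g^*$ defines a representation of $H$ on $\cV$ which commutes with $\cB$. By Notation~\ref{choices}(4), this representation is trivial. So we may write
\[
\cH=q(\ell^2\ot L^2\cM),\qquad q\in\widetilde\cB,\quad\Tr(q)<\infty,
\]
in such a way that the left action $\theta\colon M\to q\widetilde\cM q$ satisfies $\theta(u_g)=q(1\ot u_g)$.

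Each matrix entry of $\theta(v)$ satisfies the hypotheses of Lemma~\ref{structure}(3). Hence $\theta(v)=f(1\ot v)$ for a unitary $f\in q\widetilde\cB q$. The equation \eqref{system} for $i=2$ says that $u_{a_2}vu_{a_2}^*=v\,u_{b_2}vu_{b_2}^*$. Applying $\theta$ gives $f=f^2$, so $f=q$.

By Theorem~\ref{propT}, we conclude that $\theta(x)=q(1\ot x)$ for all $x\in M$. Finally, $q$ is a countable orthogonal sum of projections, each equivalent in $\widetilde\cB$ to a subprojection of some $p_X$. The corresponding subobjects $Y_n$ give the decomposition of $K=\cH p_\ut$.
\end{proof}

Propositions~\ref{necessity}, \ref{functor} and~\ref{surjective}, together with Theorem~\ref{propT}, give our main result.

\begin{theorem}\label{main}
Let $\CC$ be a countably generated W$^*$-tensor category with simple unit and a Markov trace. There are a II$_1$ factor $M$ with property (T) and a trace preserving, fully faithful unitary tensor functor $F\colon\CC\to\Emb(M)$ such that every object of $\Emb(M)$ is a direct sum of objects in the image of $F$.

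Consequently, a W$^*$-tensor category with simple unit is equivalent to $\Emb(M)$, for some II$_1$ factor $M$ with property (T), if and only if it is countably generated and carries a Markov trace for which it is complete.
\end{theorem}

We give three applications. In the rigid case, the trace defined by standard solutions of the conjugate equations is a Markov trace, with $\phi_X$ the standard left inverse \cite{LR}. Since $d_X\geq1$ for $X\neq0$, completeness is automatic.

\begin{corollary}
Let $\CC$ be a rigid C$^*$-tensor category with simple unit and countable spectrum. There is a property (T) factor $M$ with $\Emb(M)\simeq\CC$. In particular, every embedding $M\to M^t$ has finite index.
\end{corollary}

A monoid is \emph{weakly cancellative} if $xy=xy'$ and $yz=y'z$ together imply $y=y'$.

\begin{corollary}
Let $\Gamma$ be a countable monoid and $d\colon\Gamma\to(0,\infty)$ a homomorphism. The following are equivalent.
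\begin{enumerate}
\item $\Gamma$ is weakly cancellative.
\item There are a property (T) factor $M$ and pairwise non-isomorphic irreducible objects $\theta_x\colon M\to M^{d(x)}$ of $\Emb(M)$, $x\in\Gamma$, with $\theta_x\ot\theta_y\cong\theta_{xy}$, such that every embedding $M\to M^t$ is a direct sum of copies of them.
\end{enumerate}
\end{corollary}

\begin{proof}
Consider finite-dimensional $\Gamma$-graded Hilbert spaces, and give the simple object $x$ the dimension $d(x)$. Condition (M1) is clear, and it is enough to check (M2) on simple objects. It is automatic when $y=y'$. If $y\neq y'$ and $0\neq a\in\Hom(xy,xy')$, then $\phi_x(a)=0$, while $\phi_x(a\ot I_z)\neq0$ exactly when $yz=y'z$. So (M2) holds if and only if $\Gamma$ is weakly cancellative, and Theorem~\ref{main} shows that (1) implies (2). The same computation in $\Emb(M)$, with Proposition~\ref{necessity}, gives the converse.
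\end{proof}

\begin{corollary}
For every separable tracial von Neumann algebra $B$, there are a property (T) factor $M$ and a unital endomorphism $\theta$ of $M$ such that $\theta^n(M)'\cap M\cong B^{\ot n}$ for all $n$, and every embedding $M\to M^t$ is a direct sum of corners of powers of $\theta$.
\end{corollary}

\begin{proof}
Take objects $X^n$ with $\End(X^n)=B^{\ot n}$ and no non-zero arrows between different powers, and add finite direct sums and subobjects. The product traces form a Markov trace with $d_X=1$.
\end{proof}

The method does not apply to the hyperfinite factor, since both the free products and property (T) are essential to it. The question in \cite{GY} of whether every countably generated rigid category can be realized there remains open. We also do not know which categories occur when $M$ is required to be the von Neumann algebra of a property (T) group.

\appendix
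\section{Relatively hyperbolic Kazhdan groups}\label{groups}

The first lemma combines Osin's small cancellation theorem with the separability argument of Ozawa \cite{Oz1}.

\begin{lemma}\label{group}
Let $(\cN,\Tr)$ be semifinite with separable predual. There is a torsion-free property (T) group $H$, non-elementary hyperbolic relative to an infinite, finitely generated solvable subgroup $S$, such that every homomorphism from $H$ into the unitary group of a finite amplification of $\cN$ is trivial. The group $H$ is ICC and bi-exact, and $S$ is malnormal.
\end{lemma}

\begin{proof}
Let $\alpha\colon\{1,2,\dots\}\to\{0,1\}$ satisfy $\alpha(1)=1$. Consider the central extension of $\bigoplus_\Z\Z$ by $\langle c\rangle\cong\Z$ with generators $x_j$, $j\in\Z$, and relations $[x_j,x_{j+n}]=c^{\alpha(n)}$. Let $S_\alpha$ be its semidirect product with the shift $y$. This group is torsion-free, solvable, and generated by $x_0$ and $y$. Also $c=[x_0,x_1]$.

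We use \cite[Theorem 2.4]{Os1}. It says the following. Let $G$ be torsion-free and hyperbolic relative to $S$, and let $G_1\leq G$ be \emph{suitable}, meaning that $G_1$ contains two non-commensurable hyperbolic elements. Given finitely many elements of $G$, there is a torsion-free quotient in which $S$ embeds, which is hyperbolic relative to $S$, and in which the image of $G_1$ is suitable and contains the images of the given elements.

Fix a non-elementary torsion-free hyperbolic group $G_0$ with property (T). Apply the theorem to $G_0*S_\alpha$, its subgroup $G_0$, and the elements $x_0,y$. The resulting group is a quotient of $G_0$. In it, the normal closure of $c$ is suitable, by \cite[Lemma 7.1]{Os2} and \cite[Section 3]{AMO}. Apply the theorem again, to this normal closure and a finite generating set. We obtain a torsion-free quotient $H_\alpha$ of $G_0$ which is non-elementary hyperbolic relative to $S_\alpha$ and is normally generated by $c$.

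Suppose that every $H_\alpha$ has a non-trivial homomorphism $\pi_\alpha$ into some $\cU(q_\alpha\widetilde\cN q_\alpha)$ with $\Tr(q_\alpha)<\infty$. Cutting down $q_\alpha$, we may assume that $\pi_\alpha$ has no non-zero invariant vectors. Regard the $\pi_\alpha$ as representations of $G_0$. For uncountably many $\alpha$, the elements $x_0,y\in H_\alpha$ are images of one fixed pair in $G_0$. By the argument for (T3), two of these representations, $\pi_\alpha$ and $\pi_\beta$ with $\alpha\neq\beta$, have a common non-zero subrepresentation. There $[x_0,x_n]$ acts both as $c^{\alpha(n)}$ and as $c^{\beta(n)}$, for every $n$. So $c$ acts trivially, and hence so does $H_\alpha$. This is a contradiction, so some $H_\alpha$ has the required property.

A torsion-free non-elementary relatively hyperbolic group is ICC, and its peripheral subgroup is malnormal. It is bi-exact when that subgroup is amenable \cite{Oz3,Oy}.
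\end{proof}

Fix such a pair $(H,S)$. Make $V=H/S$ into a graph by joining $gS$ to $gyS$, for $g\in H$ and $y$ in a finite generating set. This graph is equivariantly quasi-isometric to the relative Cayley graph. So it is hyperbolic, and the action of $H$ on it is non-elementary and acylindrical \cite[Proposition 5.2]{Os2}. Acylindricity means that for each $\varepsilon$ there are $r$ and $k$ such that, for any two vertices at distance at least $r$, at most $k$ elements move both of them by at most $\varepsilon$.

\begin{lemma}\label{schottky}
For any finite sets $F_1,F_2,\ldots\subset V$, there are $a_i,b_i\in H$ satisfying {\rm(S1)} and {\rm(S2)}.
\end{lemma}

\begin{proof}
Let $(\cdot|\cdot)$ be the Gromov product at $o$, extended to the boundary. It is $S$-invariant. Choose $\kappa$ such that $(x|z)\geq\min\{(x|y),(y|z)\}-\kappa$ always holds. Let $t\in H$ be loxodromic, with attracting point $\xi$.

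We claim that $L=\sup\{(s\xi|\xi):e\neq s\in S\}$ is finite. There is a constant $C$ with $(t^no|\xi)\geq d(o,t^no)-C$ for all $n\geq0$. Take $r,k$ for $\varepsilon=2C+4\kappa$, and fix $n$ with $d(o,t^no)\geq r$. Suppose that $(s\xi|\xi)\geq d(o,t^no)+k\kappa$. For $0\leq j\leq k$ we then have $(s^j\xi|\xi)\geq d(o,t^no)$, and hence $d(s^jt^no,t^no)\leq\varepsilon$. These $k+1$ elements also fix $o$, so they are not all distinct. As $H$ is torsion-free, $s=e$. This proves the claim.

Take a loxodromic element $t'$ having no fixed point in common with $t$. The fixed points of $t^mt't^{-m}$ tend to $\xi$ and differ from it. Passing to a subsequence, we get loxodromic elements $t_i$ whose fixed points $\xi_i^\pm$ are pairwise distinct, tend to $\xi$, and satisfy $(\xi_i^\pm|\xi)>L+2\kappa$. For $s\neq e$ this forces $(s\xi_j^{\epsilon'}|\xi_i^\epsilon)\leq L+2\kappa$. Moreover, each $\xi_i^\epsilon$ is isolated among the points $\xi_j^{\epsilon'}$. So there are finite constants $L_i$ with
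\begin{equation}\label{isolated}
(s\xi_i^\epsilon\,|\,s'\xi_j^{\epsilon'})\leq\min\{L_i,L_j\}\qquad\text{whenever }(s,i,\epsilon)\neq(s',j,\epsilon').
\end{equation}

Put $a_i=t_i^{2n_i}$ and $b_i=t_i^{n_i}$. If $z\in D(y)$, then $(z|y)\geq\frac12d(o,y)-1$. So for large $n_i$, every $z\in D(a_i^\epsilon o)$ satisfies $(z|\xi_i^\epsilon)>L_i+\kappa$. Since $D(sy)=sD(y)$, condition (S1) follows from \eqref{isolated}.

Let $r_i=d(o,b_io)=d(b_io,a_io)$. We have $d(o,a_io)\geq2r_i-C_i$, where $C_i$ does not depend on $n_i$. The four point inequality gives
\[
d(z,b_io)+d(o,a_io)\leq\max\{d(z,o),d(z,a_io)\}+r_i+2\kappa .
\]
Therefore (S2) holds as soon as $r_i\geq C_i+2\kappa+3+\max_{x\in F_i}d(o,x)$. This too is true for large $n_i$.
\end{proof}

\section{Technical results on bimodules}\label{technical}

The first result is a relative form of Ozawa's solidity theorem \cite{Oz2}. For weakly amenable groups it follows from the work of Popa and Vaes \cite{PV1}; see \cite{DD} for a version in measure equivalence. We give a direct proof that does not use weak amenability.

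\begin{lemma}\label{solid}
Let $H$ be a bi-exact group acting on a tracial von Neumann algebra $P$, and suppose that $M=P\rtimes H$ is a factor. Let $Q_1,Q_2$ be II$_1$ factors with property (T). Every non-zero finite $(Q_1\ovt Q_2)$-$M$ bimodule contains a non-zero finite $Q_i$-$P$ sub-bimodule for $i=1$ or $i=2$.
\end{lemma}

\begin{proof}
Replacing $P$ by $M_n(P)$, we may assume that the bimodule is $qL^2M$, with $Q_1\ovt Q_2\subset qMq$. Suppose that it is a weakly mixing $Q_1$-$P$ bimodule. By \cite[Corollary 2.3]{Po2}, there are unitaries $y_n\in Q_1$ with $\|E_P(y_nu_g^*)\|_2\to0$ for all $g\in H$.

Let $\xi$ be the class of $(y_n)$ in a Hilbert space ultrapower of $L^2M$. It is $Q_2$-central, and $\cK_0=\overline{M\xi M}$ is a normal $M$-$M$ bimodule. It is also generated by $\xi$ under the algebraic crossed product $M_0\subset M$.

Let $\ell^\infty(H)$ act diagonally on $L^2M=\bigoplus_g(L^2P)u_g$, and put
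\[
\cS=\{f\in\ell^\infty(H):f(g\,\cdot)-f\in c_0(H)\text{ for all }g\in H\},\qquad\cK_1=\overline{\operatorname{span}}\,\cS\cK_0 .
\]
The ideal $c_0(H)$ annihilates $\cK_1$. So $\cK_1$ is invariant under both actions of $M_0$. On $\cK_1$, the algebra $\cS$ commutes with the left action of $M_0$ and with the right action of $P$. The unitaries $U_g\zeta=\zeta u_g^*$ normalize $\cS$ and act on it by right translation.

Thus $\cK_1$ is spanned by the ranges of $M_0$-$P$ bimodular maps from $\cK_0$. Hence there is an $M_0$-$P$ bimodular isometry $W\colon\cK_1\to\cK_0\ot\ell^2$. In particular, the left action of $M_0$ on $\cK_1$ extends to a normal representation $\pi$ of $M$. It commutes with $\cS$ and with the right action of $M_0$, and on $\cK_0$ it is the original left action.

Let $e$ be the projection of the ultrapower onto $\cK_0$, and define
\[
\Phi\colon\langle M,e_P\rangle\to B(\cK_1),\qquad\Phi(T)=W^*(eTe\ot1)W.
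\]
This map is unital and completely positive. It extends $\pi$, and its range commutes with the right action of $P$.

By bi-exactness, the right translation action of $H$ on $\cS$ is amenable \cite[Proposition 15.2.3]{BO}. So there are finitely supported maps $\eta_k\colon H\to\cS_+$ with $\sum_g\eta_k(g)^2=1$ and
\[
\Big\|\sum_g\big(U_h\eta_k(h^{-1}g)U_h^*-\eta_k(g)\big)^2\Big\|\longrightarrow0\qquad\text{for all }h\in H.
\]
Let $\Psi$ be a pointwise weak limit point of the maps
\[
T\longmapsto\sum_g\eta_k(g)\,U_g\Phi(T)U_g^*\,\eta_k(g).
\]
Then $\Psi$ is unital and completely positive, and it extends $\pi$. Its range commutes with the right action of $P$ and with every $U_h$. After compression to $\cK_0$, its range therefore commutes with the right action of $M$.

Since $\xi$ is $Q_2$-central, $T\mapsto\langle\Psi(T)\xi,\xi\rangle$ is a $Q_2$-central positive functional on $q\langle M,e_P\rangle q$ which extends the trace of $qMq$. By \cite[Theorem 2.1]{OP}, the bimodule $qL^2M\ot_PL^2Mq$ has almost $Q_2$-central unit vectors. By property (T) it has a non-zero central vector, and (F1) concludes the proof.
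\end{proof}

The second result is a variant, with coefficients in $\cB$, of Popa's construction of coarse hyperfinite subfactors \cite{Po3}.

\begin{lemma}\label{coarse}
Let $\cB$ be semifinite, and let $Q$ be a II$_1$ factor admitting no non-zero finite $Q$-$\cB$ bimodule. Put $\cQ=\cB\ovt Q$. Let $\cL$ be a separable $Q$-$\cQ$ bimodule without non-zero $Q$-central vectors. Then there is a hyperfinite II$_1$ subfactor $R\subset Q$ such that, with $\cR=\cB\ovt R$, the $R$-$\cR$ bimodule $\cL\oplus(L^2\cQ\ominus L^2\cR)$ is weakly mixing. In particular, the $R$-$R$ bimodule $L^2Q\ominus L^2R$ is weakly mixing.
\end{lemma}

\begin{proof}
\emph{Step 1: local quantization.} Let $N$ be a II$_1$ factor, and let $\zeta$ be a vector in an $N$-$N$ bimodule, orthogonal to the central vectors. We show that there are partitions of unity $p_1,\dots,p_k\in N$, with $\tau(p_i)=1/k$ and $k$ arbitrarily large, for which $\|\sum_ip_i\zeta p_i\|$ is arbitrarily small. By taking direct sums, this then holds for finitely many vectors at once.

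The closed convex hull of the vectors $u\zeta u^*$, $u\in\cU(N)$, contains $0$. So $\|u\zeta u^*-\zeta\|\geq\|\zeta\|$ for some unitary $u$, which we may take in a matrix subfactor $D$. If $P_D$ is the projection onto the $D$-central vectors, it follows that $\|P_D\zeta\|^2\leq\frac34\|\zeta\|^2$. Repeating this with $P_D\zeta$ and $D'\cap N$, we find $D\cong M_k(\C)$ with $k$ as large and $\|P_D\zeta\|$ as small as we wish. Now let $p_1,\dots,p_k$ be the minimal projections of a Haar random maximal abelian subalgebra of $D$. By Schur's lemma, the mean of $\|\sum_ip_i\zeta p_i\|^2$ is $\|P_D\zeta\|^2+\|\zeta-P_D\zeta\|^2/(k+1)$.

\emph{Step 2: one tensor factor.} Put $\cL^+=\cL\oplus L^2\cQ$. Call $\xi\in\cL^+$ bounded if $\|\xi\|_\infty=\|\langle\xi,\xi\rangle_\cQ\|^{1/2}$ is finite. Let $D\subset Q$ be a matrix subfactor and $N=D'\cap Q$. The $N$-central vectors of $\cL^+$ are those of $L^2(\cB\ot D)$. By the hypothesis on $Q$ and (F1), $\cL^+\ot_\cB\overline{\cL^+}$ has no non-zero $N$-central vectors.

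Fix $\varepsilon>0$, finitely many bounded vectors $\xi$, finitely many bounded vectors $\eta\perp L^2(\cB\ot D)$, and finitely many $y\in L^2\cQ$. We claim that $N$ contains a unital copy of $M_2(\C)$, with Pauli basis $s_0=1,s_1,s_2,s_3$, such that
\begin{equation}\label{pauli}
\|\langle\xi s_l,s_1\eta\rangle_\cB\|_2<\varepsilon\quad(0\leq l\leq3),\qquad\|E_\cB(s_ly)\|_2<\varepsilon\quad(1\leq l\leq3).
\end{equation}

Apply Step 1 to the vectors $\eta$ and $\eta\ot_\cB\overline\eta$. Choose Pauli matrices $s_{l,i}$ in each $p_iNp_i$. Take independent uniform signs $\epsilon_{1,i},\epsilon_{2,i}$, put $\epsilon_{3,i}=\epsilon_{1,i}\epsilon_{2,i}$, and let $s_l=\sum_i\epsilon_{l,i}s_{l,i}$ for $l\geq1$. Bessel's inequality gives
\begin{equation}\label{bessel}
\sum_i\|E_\cB(s_{l,i}\,y)\|_2^2\leq\|y\|_2^2/k ,
\end{equation}
and the left side is the mean of $\|E_\cB(s_ly)\|_2^2$. For $l=0$, the mean of $\|\langle\xi,s_1\eta\rangle_\cB\|_2^2$ is
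\[
\sum_i\|\langle\xi,s_{1,i}\eta\rangle_\cB\|_2^2
=\Big\langle\xi\ot\overline\xi,\sum_is_{1,i}(\eta\ot\overline\eta)s_{1,i}\Big\rangle
\leq\|\xi\ot\overline\xi\|\,\Big\|\sum_ip_i(\eta\ot\overline\eta)p_i\Big\| .
\]
For $l\geq1$, write $\langle\xi s_l,s_1\eta\rangle_\cB=\sum_{i,j}\epsilon_{1,i}\epsilon_{l,j}c_{ij}$, where $c_{ij}=\langle\xi s_{l,j},s_{1,i}\eta\rangle_\cB$. The terms with $i=j$ add up to $\langle\xi,\sum_i\pm s_{1,i}\eta s_{l,i}\rangle_\cB$, whose $2$-norm is at most $\|\xi\|_\infty\|\sum_ip_i\eta p_i\|$. By \eqref{bessel}, the mean square norm of the sum of the other terms is at most
\[
2\sum_{i,j}\|c_{ij}\|_2^2\leq\frac2k\sum_i\|\langle\xi,s_{1,i}\eta\rangle_\cQ\|_2^2\leq\frac2k\|\xi\|_\infty^2\|\eta\|^2 .
\]
All these bounds can be made arbitrarily small. So some choice of signs satisfies \eqref{pauli}.

\emph{Step 3: iteration.} Let $(\xi_a)$ be a dense sequence of bounded vectors in $\cL^+$. We construct matrix subfactors $D_m=D_{m-1}\ot M_2(\C)$ of $Q$, starting from $D_0=\C$, and unitaries $s^{(m)}\in D_m$. Write $E_m$ for the projection onto $L^2(\cB\ot D_m)$, and put
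\[
y_{a,b,m}=\big\langle\xi_a,\,s^{(m)}(\xi_b-E_{m-1}\xi_b)\big\rangle_\cQ,\qquad a,b\leq m.
\]
At stage $m$ we apply Step 2 with $D=D_{m-1}$ and take $s^{(m)}=s_1$. We use the vectors $\xi_ax$ and $\xi_b-E_{m-1}\xi_b$ with $a,b\leq m$, and the elements $x^*y_{a,b,j}$ with $j<m$, where $x$ runs through an orthonormal basis of $D_{m-1}$. For small enough $\varepsilon$, \eqref{pauli} gives
\[
\|E_my_{a,b,m}\|_2\leq2^{-m},\qquad\|(E_m-E_{m-1})y_{a,b,j}\|_2\leq2^{-m}\quad(j<m).
\]

Let $R$ be generated by the $D_m$. Then $\|E_\cR(y_{a,b,m})\|_2\leq2^{1-m}$. Since $E_{m-1}\xi_b\to E_\cR\xi_b$ in norm, we obtain
\[
\big\|\big\langle\xi_a,\,s^{(m)}(\xi_b-E_\cR\xi_b)\big\rangle_\cR\big\|_2\longrightarrow0\qquad\text{for all }a,b.
\]
Put $\cK=\cL^+\ominus L^2\cR$. It follows that conjugation by $s^{(m)}$ tends weakly to $0$ on $\cK\ot_\cR\overline\cK$. By (F1), $\cK$ is weakly mixing. Finally, a finite $R$-$R$ sub-bimodule of $L^2Q\ominus L^2R$, tensored with $pL^2\cB$ for a projection $p$ of finite trace, is a finite sub-bimodule of $\cK$. This gives the last statement.
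\end{proof}

\end{document}
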